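\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,epigraph}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
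\newcommand{\fm}{\mathfrak m}
\newcommand{\uRep}{\underline{\mathrm{Rep}}}
\newcommand{\Spech}{\operatorname{Spec}^h}
\newcommand{\sto}{\rightsquigarrow}
\newcommand{\ideal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\thick}{thick}

\begin{document}
\title{Thick tensor ideals of complexes over Deligne's category $\uRep(S_t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the thick tensor ideals of the bounded homotopy category of Deligne's category $\uRep(S_t)$, over every field and for every $t$. To do so we compute its Balmer spectrum, including the topology. In characteristic $p$ the spectrum consists of a closed point and of one copy of the homogeneous spectrum of the Pontryagin ring $H_*(\Omega^\infty\Sigma^\infty S^1)$ for each integer $n\geq 0$ reducing to $t$. These copies are glued by a rule which is read off from the Dyer--Lashof operations on the Tate cohomology of the group of order $p$. In particular, for $t\in\F_p$ the spectrum has infinite Krull dimension and there are uncountably many thick tensor ideals.
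\end{abstract}

\maketitle

\epigraph{``Well! I've often seen a cat without a grin,'' thought Alice; ``but a grin without a cat!''}{\textit{Alice's Adventures in Wonderland}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Thick tensor ideals}
Given two objects of a tensor triangulated category $\K$, one would like to know whether the first can be built from the second using cones, summands and tensor products. This is the problem of classifying the thick tensor ideals of $\K$. For rigid $\K$ it is equivalent to computing the Balmer spectrum $\Spc\K$ as a topological space \cite{Bal05}.

For the representations of a finite group the problem was solved by Benson, Carlson and Rickard \cite{BCR}. For complexes of permutation modules it was solved by Balmer and Gallauer \cite{BG}, who found one stratum for each conjugacy class of $p$-subgroups. Much less is known for interpolation categories. Barthel, Hyslop and Ramzi \cite{BHR} described many points in the spectrum of a derived form of $\uRep(GL_t)$ in characteristic $0$. Coulembier and Snowden \cite[\S2]{CS} proposed bringing tensor triangular geometry to oligomorphic tensor categories, starting with the second Delannoy category. We solve the classification problem for the basic example of an oligomorphic tensor category.

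\subsection{Deligne's category}
Let $\kk$ be a field and $t\in\kk$. We write $\uRep(S_t)$ for the additive Karoubi envelope of the partition category with parameter $t$ \cite{Del}, and put
\[
 \K_t=K^b(\uRep(S_t)),\qquad N_t=\{n\in\Z_{\geq0}\ |\ n=t\text{ in }\kk\}.
\]
The generator $X$ interpolates the permutation representation, and a summand $X^{[n]}$ of $X^{\otimes n}$ interpolates the functions on $n$-tuples of distinct points.

The tensor ideals of the additive category $\uRep(S_t)$ are known. In characteristic $0$ they were found by Comes and Ostrik \cite{CO}. Over any field, the classification of Entova-Aizenbud and Heidersdorf \cite{EAH} shows that each non-zero tensor ideal is generated by some $X^{[n]}$, so the ideals form a chain. Abelian versions of $\uRep(S_t)$ in positive characteristic are studied by Ganapathy, Harman and Snowden \cite{GHS}. We know of no earlier description of $\Spc\K_t$ in positive characteristic.

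\subsection{Classification of thick tensor ideals}
One might expect the ideals of $\K_t$ to form a chain as well. The reason they do not can be seen at $t=0$. Killing $X$ in the additive category leaves only vector spaces. Killing $X$ in $\K_0$ leaves a class $x$ of degree one, because the composite $\one\to X\to\one$ now vanishes for two different reasons.

\begin{introtheorem}[Theorem \ref{thm:free}]
The idempotent completion $\cL$ of $\K_0/\ideal X$ is the category of perfect modules over the free $E_\infty$-algebra $E$ on $x$.
\end{introtheorem}

Thus $\pi_*E\cong H_*(\Omega^\infty\Sigma^\infty S^1;\kk)$. Let $R$ be this graded ring modulo nilpotents. In characteristic $0$ we have $R=\kk$. In characteristic $p$ it is a polynomial ring $\kk[\cG]$ on an infinite set $\cG$ of iterated Dyer--Lashof operations $g=Q^Ix$, recalled in Section \ref{ssec:DL}.

For $n\in N_t$, restriction to the stabilizer of $n$ points gives a functor $\Phi_n:\K_t\to\K_0\to\cL$. For a homogeneous prime $\fp$ of $R$ we put
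\[
 \cP(n,\fp)=\{C\in\K_t\ |\ (\pi_*\Phi_nC)_\fp=0\}.
\]

\begin{introtheorem}[Theorem \ref{thm:points}]
The primes of $\K_t$ are the zero ideal and the $\cP(n,\fp)$, where $n\in N_t$ and $\fp\in\Spech R$. They are pairwise distinct.
\end{introtheorem}

If $N_t$ is empty, then $\K_t$ has only the two trivial thick tensor ideals. If $\operatorname{char}\kk=0$ and $t\in\Z_{\geq0}$, it has exactly one more. In the rest of the introduction we assume that $\operatorname{char}\kk=p$ and $t\in\F_p$.

Let $u$ be the polynomial generator of $H^*(C_p;\kk)$, and let $\xi\in\widehat H^{-1}(C_p;\kk)$ be the class defined by $\kk\to\kk C_p\to\kk$ (see Section \ref{ssec:translation}). For $g=Q^Ix\in\cG$ write $Q^I\xi=c_gu^{-d_g}$, where $c_g\in\F_p$ and $d_g>0$ is determined by the degree of $g$. For $j\geq0$ define a graded homomorphism
\begin{equation}\label{eq:theta}
 \theta_j:R\longrightarrow R[u_1^{\pm1},\ldots,u_j^{\pm1}],\qquad
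 g\longmapsto g+c_g\bigl(u_1^{-d_g}+\cdots+u_j^{-d_g}\bigr).
\end{equation}
For a homogeneous ideal $J\subseteq R$ put
\begin{equation}\label{eq:T}
 T_j(J)=\bigl\{f(0,\ldots,0)\ \big|\ f\in R[u_1,\ldots,u_j]\cap\theta_j(J)R[u_1^{\pm1},\ldots,u_j^{\pm1}]\bigr\}.
\end{equation}
Geometrically, we translate $V(J)$ by $j$ points of a fixed monomial curve and let these points go to infinity. The ideal $T_j(J)$ cuts out the limit.

\begin{introtheorem}[Theorem \ref{thm:order}]
We have $\cP(m,\fq)\subseteq\cP(n,\fp)$ if and only if $m=n+pj$ for some $j\geq0$ and $T_j(\fp)\subseteq\fq$.
\end{introtheorem}

Recall that a subset of $\Spech R$ is \emph{Thomason} if it is a union of zero sets of finitely generated homogeneous ideals.

\begin{introtheorem}[Theorem \ref{thm:classification}]
The non-zero thick tensor ideals of $\K_t$ are in bijection with the sequences $(Z_n)_{n\in N_t}$ of Thomason subsets of $\Spech R$ such that
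\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z_n=\Spech R$ for all large $n$;
\item $V(T_j(\fp))\subseteq Z_{n+pj}$ for all $\fp\in Z_n$ and $j\geq1$.
\end{enumerate}
\end{introtheorem}

\subsection{Examples}
The ideals coming from the additive category are those for which each $Z_n$ is empty or everything. There are uncountably many others (Example \ref{ex:many}). The classification also has consequences which do not mention spectra. For $n\in N_t$, a complex $C\in\K_t$ can be evaluated at $X=\kk^n$, giving a complex of vector spaces $C(n)$.

\begin{introcorollary}[Corollary \ref{cor:exact}]
If $C(n+p^2)$ is exact, then $C(n)$ is exact.
\end{introcorollary}

\subsection{Further directions}
We do not treat the larger category of interpolated Young modules or the abelian categories of \cite{GHS}, which depend on a $p$-adic parameter. Nor do we compute the homological spectrum of $\K_t$. By \cite{BHR,Cou}, the homological spectrum need not agree with the Balmer spectrum in general.

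\part{Preliminaries}

\section{Tensor triangulated categories}

\subsection{The spectrum}\label{ssec:spectrum}
By a \emph{tt-category} we mean a small, rigid, idempotent complete, $\kk$-linear stable symmetric monoidal $\infty$-category. A \emph{tt-functor} is exact, $\kk$-linear and symmetric monoidal. Quotients, localizations and tensor products $\boxtimes$ over $\kk$ are always idempotent completed. We write $\pi_iM=\Hom(\one[i],M)$. The thick subcategory generated by $M$ is $\thick(M)$, and the thick tensor ideal is $\ideal M$. For primes we write $\cP\sto\cQ$ if $\cQ$ lies in the closure of $\cP$, that is, if $\cQ\subseteq\cP$.

We use the following results of Balmer.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B:class} Taking supports is a bijection from the thick tensor ideals of $\K$ to the Thomason subsets of $\Spc\K$ \cite{Bal05}. As in any spectral space, a subset is Thomason if and only if it is open in the constructible topology and closed under specialization.
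\item\label{B:rho} There is a natural continuous map $\rho:\Spc\K\to\Spech\pi_*\one$ with $\rho^{-1}V(f)=\supp\cone(f)$. It is surjective if $\pi_*\one$ is coherent \cite[Theorems 5.3 and 7.3]{Bal10}.
\item\label{B:image} If a tt-functor has a right adjoint $U$, its image on spectra is $\supp U(\one)$ \cite[Theorem 1.7]{Bal18}.
\item\label{B:split} If $\supp M$ is a disjoint union of two closed sets, then $M$ is a direct sum of two objects with these supports \cite[Theorem 2.11]{Bal07}.
\item\label{B:up} Extension of scalars along a separable commutative algebra of finite degree satisfies going-up: every specialization of the image of a point is the image of a specialization of that point \cite[Theorem 1.5]{Bal16}.
\end{enumerate}

\subsection{Excision}
The next lemma is a version of the Tate intermediate value theorem of Balmer and Sanders \cite{BS}. We prove the form that we need.

\begin{lemma}\label{lem:excision}
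Let $F:\K\to\D$ be a tt-functor, $\varphi=\Spc F$ and $a\in\K$. Assume that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi_*c\to\pi_*Fc$ is bijective for all $c\in\ideal a$;
\item $\ideal{Fa}$ is generated by $F\ideal a$ as a thick subcategory.
\end{enumerate}
Let $\cP\sto\cQ$ with $\cP\notin\supp a$ and $\cQ\in\supp a$. Then there are $\cP'\sto\cQ'$ in $\Spc\D$ with
\[
 \cP'\notin\supp Fa,\qquad \cQ'\in\supp Fa,\qquad \cP\sto\varphi(\cP'),\qquad\varphi(\cQ')\sto\cQ.
\]
\end{lemma}

\begin{proof}
Replace $\K$ by $\K/\cQ$ and $\D$ by $\D/\ideal{F\cQ}$. Condition (ii) is clearly preserved. For (i), note that in $\K/\cQ$ the homotopy groups of $c$ are $\pi_*(f\otimes c)$, where $f$ is the idempotent ind-object of the localization. The object $f\otimes c$ is a filtered colimit of objects of $\ideal a$, and $Ff$ is the idempotent for $\ideal{F\cQ}$. So (i) is preserved too. We may therefore assume that $\cQ=0$, so that every prime of $\K$ specializes to $\cQ$.

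By (i) and rigidity, $F$ is bijective on $\Hom(c,b)$ for all $c\in\ideal a$ and $b\in\K$. By (ii) it restricts to an equivalence $\ideal a\to\ideal{Fa}$.

Put $Y=\supp Fa$, and let $Y^+$ be the set of points having a specialization in $Y$. It is closed in the constructible topology. For $b\notin\cP$ consider the constructible set $W_b=\supp(Fb)\setminus Y$. These sets form a directed family, with intersection $\varphi^{-1}(\overline{\{\cP\}})\setminus Y$. If the lemma fails, this intersection misses $Y^+$. By compactness some $W_b$ misses $Y^+$. Then $W_b$ is closed under specialization, and hence closed.

By \ref{B:split} we get $Fb=d_1\oplus d_2$ with $d_1\in\ideal{Fa}$ and $d_2\otimes Fa=0$. The inclusion of $d_1$ lifts to a morphism $b_1\to b$ with $b_1\in\ideal a$. Its cone $c$ satisfies $F(c\otimes a)=0$, so $c\otimes a=0$. As the zero ideal is prime and $a\neq0$, we get $c=0$. Thus $b\in\ideal a\subseteq\cP$, a contradiction.
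\end{proof}

\section{Deligne's category}

\subsection{Restriction and induction}
The space $\Hom(X^{\otimes r},X^{\otimes s})$ has a basis indexed by the partitions of a set with $r+s$ elements. The object $X$ is the universal \'etale algebra of dimension $t$ \cite[\S8]{Del}. We write $\eta:\one\to X$ for its unit and $\varepsilon:X\to\one$ for its counit, so that $\varepsilon\eta=t$.

We also use the description of Harman and Snowden \cite[\S14]{HS}. There $X^{[r]}$ is attached to the $S_\infty$-set of $r$-tuples of distinct positive integers. Morphisms are invariant functions on products of such sets, and they are composed by integration. The complement of $r$ points has measure $t-r$.

The pointwise stabilizer $U$ of $\{1,\ldots,n\}$ is again an infinite symmetric group. Restriction to $U$ and the induction $Y\mapsto S_\infty\times_UY$ give functors
\[
 \Res_n:\uRep(S_t)\to\uRep(S_{t-n}),\qquad \Ind_n:\uRep(S_{t-n})\to\uRep(S_t).
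\]
The first is a tensor functor with $\Res_nX=\one^{\oplus n}\oplus X$. The second satisfies $\Ind_nX^{[r]}=X^{[n+r]}$, and induced morphisms act fibrewise over $S_\infty/U$. Invariant functions on $(S_\infty\times_UY)\times Y'$ are the same as $U$-invariant functions on $Y\times Y'$. Hence $\Ind_n$ is adjoint to $\Res_n$ on both sides, and $\Ind_n\Res_n=X^{[n]}\otimes-$. We extend both functors to complexes.

\begin{lemma}\label{lem:res}
\mbox{}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X^{[n+1]}\in\ideal{X^{[n]}}$. If $n\notin N_t$, the two objects generate the same ideal.
\item $\ideal{\Res_nX^{[n+1]}}=\ideal X$ and $\Ind_n\ideal X\subseteq\ideal{X^{[n+1]}}$.
\item For $D\in\K_{t-n}$ we have $\Res_n\Ind_nD\cong D^{\oplus n!}\oplus D'$ with $D'\in\ideal X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The object $X^{[n+1]}$ is a summand of $X^{[n]}\otimes X$. Pullback followed by pushforward gives maps $X^{[n]}\to X^{[n+1]}\to X^{[n]}$ with composite $t-n$. This proves (a).

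The object $\Res_nX^{[n+1]}$ is a sum of objects $X^{[r]}$ with $r\geq1$, and $r=1$ occurs. The objects $X^{[r]}$ with $r\geq1$ generate $\ideal X$ as a thick subcategory. This proves (b).

For (c), decompose $\Res_n\Ind_nD$ according to the $U$-orbits on $S_\infty/U$. Each of the $n!$ fixed points contributes a copy of $D$. The other orbits contribute objects of $\ideal X$.
\end{proof}

\subsection{The closed point}

\begin{proposition}\label{prop:closed}
Every non-zero thick tensor ideal of $\K_t$ contains $X^{[N]}$ for some $N$. In particular, the zero ideal is prime.
\end{proposition}

\begin{proof}
Let $\cA_r$ be the subcategory of summands of sums of the $X^{\otimes s}$ with $s\leq r$. Let $C\neq0$ be a complex. Since $\uRep(S_t)$ is Krull--Schmidt, we may assume that the differentials of $C$ lie in the radical. Choose $r$ minimal such that all terms of $C$ lie in $\cA_r$.

For $Y\in\cA_r$, let $W(Y)$ and $W'(Y)$ be the quotients of $\Hom(X^{\otimes r},Y)$ and $\Hom(Y,X^{\otimes r})$ by the morphisms factoring through $\cA_{r-1}$. We have $W(X^{\otimes r})=\kk S_r$, so $W$ is a full functor to projective $\kk S_r$-modules. Hence $W(C)$ is a non-zero bounded complex of projective modules with radical differentials. In particular it is not exact.

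Write $\Res_{3r}X=\one^{\oplus3r}\oplus X$, and name the $3r$ fixed points $a_i,b_i,c_i$ for $1\leq i\leq r$. As in the construction of Specht modules, put
\[
 v=\bigotimes_i(a_i-b_i):\one\to\Res_{3r}X^{\otimes r},\qquad
 v'=\bigotimes_i(a_i^*-c_i^*):\Res_{3r}X^{\otimes r}\to\one.
\]
A partition diagram $X^{\otimes r}\to X^{\otimes s}$ with $s<r$ either joins two inputs or has an input as a singleton block. In both cases it kills $v$. The dual statement holds for $v'$. Composition with $v$ and $v'$ therefore gives maps
\[
 W(Y)\otimes\one\longrightarrow\Res_{3r}Y\longrightarrow W'(Y)^*\otimes\one,
\]
natural in $Y\in\cA_r$.

Their composite is an isomorphism. Indeed, for $Y=X^{\otimes r}$ we have $v'\sigma v=\delta_{\sigma,1}$ for $\sigma\in S_r$, and for $Y\in\cA_{r-1}$ both ends vanish. So $W(C)\otimes\one$ is a summand of the complex $\Res_{3r}C$, and hence so is a shift of $\one$. Applying $\Ind_{3r}$ gives $X^{[3r]}\in\ideal C$. The last claim follows since $X^{[N]}\otimes X^{[N']}\neq0$.
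\end{proof}

\part{The quotient by the generator}

\section{A free commutative algebra}

\subsection{The class $x$}\label{ssec:kappa}
Let $\cA$ be a rigid additive tensor category and $F:K^b(\cA)\to\cT$ a tt-functor. Let $\one\xrightarrow{\eta}Y\xrightarrow{\varepsilon}\one$ be morphisms of $\cA$ with $\varepsilon\eta=0$ and $FY=0$. We have chain maps
\[
 \one[1]\xrightarrow{\ \eta\ }\cone(\varepsilon)\longleftarrow\one,
\]
and $F$ inverts the second one. We obtain a class $\kappa(\eta,\varepsilon)\in\pi_1\one_\cT$. It is additive in $\eta$. If $h:Y\to Y'$ is a morphism with $FY'=0$ and $\varepsilon=\varepsilon'h$, then
\begin{equation}\label{eq:kappa}
 \kappa(\eta,\varepsilon)=\kappa(h\eta,\varepsilon').
\end{equation}

Let $\cL=\K_0/\ideal X$, and let $E$ be the $E_\infty$-algebra of endomorphisms of its unit. The unit generates $\cL$ as a thick subcategory, so $\cL\simeq\Perf(E)$. The unit and counit of $X$ define $x=\kappa(\eta,\varepsilon)\in\pi_1E$.

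\begin{theorem}\label{thm:free}
$E$ is the free $E_\infty$-algebra over $\kk$ on the class $x$.
\end{theorem}

\begin{proof}
We proceed in four steps.
\begin{enumerate}[itemindent=0pt,leftmargin=*]
\item Let $L$ be the augmented \v Cech complex $\cdots\to X^{\otimes2}\to X\to\one$, whose differential is the alternating sum of the counits. The comultiplication of $X$ gives a contraction of $X\otimes L$, and the fibre of $\one\to L$ is built from positive tensor powers of $X$. Hence $L$ is an idempotent algebra in the ind-completion of $\K_0$, and $L\otimes-$ is the localization killing $X$. Thus $E=\Gamma(L)$ as commutative algebras, where $\Gamma=\RHom(\one,-)$.

\item The coalgebra $X$ defines a symmetric monoidal functor $I\mapsto X^{\otimes I}$ on the opposite $\mathrm{Fin}^{op}$ of the category of finite sets. It extends to the category $\mathcal F$ of $D(\kk)$-valued presheaves on $\mathrm{Fin}^{op}$, with Day convolution. The \v Cech complex and its contraction use only the coalgebra structure. So $L$ is the image of an idempotent algebra $L_0\in\mathcal F$ given by the same complex. Concatenation of tensors is a unital chain map $L_0\otimes L_0\to L_0$, so it represents the multiplication of $L_0$.

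\item The space $\Gamma(X^{\otimes I})$ has as a basis the partitions of $I$. Since $t=0$, a map $I'\to I$ acts by pulling back a partition if it meets every block, and by zero otherwise.

Define a symmetric sequence $W(I)$ by letting $W(I)(J)$ be the span of the surjections $I\to J$. A map $I'\to I$ acts by composition, non-surjective maps being read as zero. Disjoint union makes $W$ lax symmetric monoidal. The group $S_j$ acts freely on surjections onto $\{1,\ldots,j\}$. Therefore
\begin{equation}\label{eq:orbits}
 \Gamma(X^{\otimes I})=\bigoplus_{j\geq0}W(I)(j)_{hS_j}
\end{equation}
as lax symmetric monoidal functors from $\mathrm{Fin}^{op}$ to vector spaces. By the universal property of Day convolution \cite[\S4.8.1]{Lur}, $W$ extends to a colimit preserving lax symmetric monoidal functor on $\mathcal F$, and \eqref{eq:orbits} extends with it. So $W(L_0)$ is a commutative algebra in symmetric sequences, and $E=\bigoplus_jW(L_0)(j)_{hS_j}$.

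\item Let $K(J)$ be the complex spanned by all words in the alphabet $J$, graded by length, with the alternating sum of deletions as differential. It is exact for $J\neq\varnothing$, and $K(\varnothing)=\kk$. The complex $W(L_0)(J)$ is its quotient by the words which omit a letter. This is the total cofibre of the cube $(K(J'))_{J'\subseteq J}$, so it is equivalent to $\kk[\,|J|\,]$.

Its homology is spanned by the orderings of $J$. These are permuted transitively, so each of them is a generator. An ordering is a product of one-letter words. It follows that $W(L_0)$ is the free commutative algebra on the object $\kk[1]$ placed in arity one. The functor $\bigoplus_j(-)_{hS_j}$ is symmetric monoidal and preserves colimits, so it preserves free algebras. The one-letter word maps to $x$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Dyer--Lashof generators}\label{ssec:DL}
The free $E_\infty$-algebra on a class of degree one is the algebra of chains on $\Omega^\infty\Sigma^\infty S^1$. Its homology is computed in \cite[Chapter I, \S4]{CLM}. In characteristic $0$ it is the exterior algebra on $x$. In characteristic $p$ the answer is as follows.
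\begin{itemize}[itemindent=0pt,leftmargin=*]
\item For $p=2$, $\pi_*E$ is the polynomial ring on $x$ and the classes $Q^{i_1}\cdots Q^{i_r}x$ such that $i_l\leq2i_{l+1}$ and $i_1$ exceeds the degree of $Q^{i_2}\cdots Q^{i_r}x$.
\item For odd $p$, $\pi_*E$ is the free graded-commutative ring on $x$ and the classes $\beta^{e_1}Q^{i_1}\cdots\beta^{e_r}Q^{i_r}x$ such that $e_l\in\{0,1\}$, $i_l\leq pi_{l+1}-e_{l+1}$, and $2i_1$ exceeds the degree of $\beta^{e_2}Q^{i_2}\cdots\beta^{e_r}Q^{i_r}x$.
\end{itemize}
Here $Q^i$ raises degrees by $i$ for $p=2$, and $\beta^eQ^i$ raises them by $2i(p-1)-e$ for odd $p$. These operations are defined, natural and additive on all $E_\infty$-algebras over $\kk$ \cite{May}.

We abbreviate a generator to $Q^Ix$. Let $\cG$ be the set of all generators for $p=2$, and of the generators of even degree for odd $p$. Then $R=\kk[\cG]$ is the reduced ring of $\pi_*E$, and we identify their homogeneous spectra.

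For odd $p$ we need two further facts about a generator $z$ of odd degree $2n-1$. First, $\beta Q^nz$ belongs to $\cG$. This is clear for $z=x$. Otherwise $2n-1<2i_1(p-1)-e_1+2i_1$, which gives $n\leq pi_1-e_1$. Second, by Kochman's theorem \cite{Koc} there are chains $z_1,\ldots,z_{p-1}$ such that
\begin{equation}\label{eq:massey}
 [z_1]=z,\qquad dz_i=\sum_{0<l<i}z_lz_{i-l},\qquad\Bigl[\sum_{0<l<p}z_lz_{p-l}\Bigr]=\pm\beta Q^nz.
\end{equation}

\section{A thick subcategory theorem}

\subsection{Statement}
For a finite group $H$ put $\D_H=D^b(\kk H)\boxtimes\cL$. If $H$ is a $p$-group and $\operatorname{char}\kk=p$, the unit generates $\D_H$, so $\D_H\simeq\Perf(C^*(BH;\kk)\otimes E)$.

\begin{theorem}\label{thm:thick}
Let $H$ be an elementary abelian $p$-group, trivial if $\operatorname{char}\kk=0$. Then
\[
 \rho:\Spc\D_H\longrightarrow\Spech\bigl(H^*(H;\kk)\otimes\pi_*E\bigr)
\]
is a homeomorphism, and it takes $\supp M$ to $\Supp\pi_*M$. In particular $\Spc\cL\cong\Spech R$.
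\end{theorem}

For odd $p$, the Massey products \eqref{eq:massey} show that $E$ is not formal. We reduce to polynomial rings by means of the Koszul complex, following the method of Carlson and Iyengar \cite{CI}.

\subsection{Tame algebras}
In this subsection $\operatorname{char}\kk=p$. We write $\kk[y]$ for the free associative algebra on one generator, whose degree is even if $p$ is odd.

\begin{definition}
A dg algebra $A$ with graded-commutative homology is \emph{tame} if there is a map of $E_1$-algebras $\Pi=\kk[y_1]\otimes\cdots\otimes\kk[y_r]\to A$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $A$ is perfect over $\Pi$. The map $\Pi\to\pi_*A$ is injective, and its image contains the $p$-th power of every homogeneous element.
\item The identity and $M\mapsto M\otimes_\Pi A$ generate the same thick subcategory of the category of $\kk$-linear exact endofunctors of $\Perf(A)$.
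\end{enumerate}
\end{definition}

Both conditions pass to finite tensor products.

\begin{lemma}\label{lem:tame}
Let $A$ be tame and $M,N\in\Perf(A)$. If $\Supp\pi_*M\subseteq\Supp\pi_*N$, then $M\in\thick(N)$.
\end{lemma}

\begin{proof}
By (i) the same inclusion of supports holds over $\Pi$. For a formal commutative dg algebra with noetherian homology, the lemma is a consequence of \cite[Theorem 8.1]{BIK}. So $M\in\thick(N)$ over $\Pi$, and hence $M\otimes_\Pi A\in\thick(N\otimes_\Pi A)$. Now apply (ii).
\end{proof}

\begin{lemma}\label{lem:truncated}
Let $B=\kk[a]/(a^p)$, with $a$ of degree $-2n\leq0$. Then $A=\RHom_B(\kk,\kk)$ is tame.
\end{lemma}

\begin{proof}
We have $\Perf(A)\simeq\thick_B(\kk)$. Let $B'=B\otimes\Lambda(e)$ with $de=a$. This algebra is quasi-isomorphic to the exterior algebra on $a^{p-1}e$. Hence $\thick_{B'}(\kk)\simeq\Perf(\kk[y])$, with $y$ of degree $2np-2\neq0$.

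Restriction from $B'$ to $B$ fixes $\kk$, so it corresponds to extension of scalars along a map $\kk[y]\to A$. Its right adjoint $\RHom_B(B',-)$ sends $\kk$ to an extension of two shifts of $\kk$. So $A$ is perfect over $\kk[y]$, and the image of $y$ is not nilpotent. The ring $\pi_*A$ is $\Lambda(z)\otimes\kk[y]$ for odd $p$, and $\kk[z]$ with $y=z^2$ up to a scalar for $p=2$. This gives (i).

The functor in (ii) corresponds to the endofunctor $\RHom_B(B',-)$ of $\thick_B(\kk)$. This is the fibre of multiplication by $a$ on the identity functor. Since $a^p=0$, it generates the same thick subcategory as the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
In characteristic $0$ the module $E$ is an extension of $\kk$ by $\kk[1]$. For $0\neq M\in\Perf(E)$, the module $M\otimes_E\kk$ is therefore a non-zero sum of shifts of $\kk$. So $E$ lies in the localizing subcategory generated by $M$. By compactness $E\in\thick(M)$, and $\Spc\cL$ is a point.

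Now let $\operatorname{char}\kk=p$. For odd $p$ and a generator $z$ of degree $2n-1$, let $A_z$ be the free dg algebra on $z_1,\ldots,z_{p-1}$ with the differential in \eqref{eq:massey}. This is the cobar construction computing the algebra of Lemma \ref{lem:truncated}, so it is tame. Its homology is free graded-commutative on $z_1$ and $\sum_lz_lz_{p-l}$. By \eqref{eq:massey} there is a map $A_z\to E$ sending these classes to $z$ and $\pm\beta Q^nz$. For each remaining $g\in\cG$ we have a map $\kk[g]\to E$.

Since $E$ is commutative, these maps combine to a map of $E_1$-algebras from their tensor product to $E$. It is an equivalence by Section \ref{ssec:DL}. Moreover, $C^*(BH;\kk)$ is a tensor power of the algebra of Lemma \ref{lem:truncated} with $n=0$. Thus $A=C^*(BH;\kk)\otimes E$ is a sequential colimit of tame algebras $A_l$, and each $\pi_*A_l$ is a tensor factor of the next. In particular $\pi_*A$ is coherent.

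Any two objects $M,N\in\Perf(A)$ are extended from perfect modules over some $A_l$. Since $\pi_*A$ is faithfully flat over $\pi_*A_l$, Lemma \ref{lem:tame} holds for $A$ as well. For the same reason $\pi_*M$ is finitely presented, so $\Supp\pi_*M=V(f_1,\ldots,f_r)$ for some homogeneous elements $f_i$.

By Nakayama's lemma, the homotopy of $\bigotimes_i\cone(f_i)$ has the same support. This object therefore generates the same thick subcategory as $M$, and $\supp M=\rho^{-1}(\Supp\pi_*M)$. Supports separate the points of $\Spc\D_H$ and form a basis of closed sets, so $\rho$ is an embedding. It is surjective by \ref{B:rho}.
\end{proof}

\part{Classification of thick tensor ideals}

\section{The points of the spectrum}

\subsection{The strata}
For $n\geq0$ put $Y_n=\supp X^{[n]}\setminus\supp X^{[n+1]}$. For $n\in N_t$ let $\Phi_n:\K_t\to\cL$ be $\Res_n$ followed by the quotient functor.

\begin{theorem}\label{thm:points}
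The spectrum of $\K_t$ is the disjoint union of $\{0\}$ and the sets $Y_n$ with $n\in N_t$. For such $n$, the map $\fp\mapsto\cP(n,\fp)$ is a homeomorphism $\Spech R\to Y_n$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:closed} every non-zero prime lies in some $Y_n$. By Lemma \ref{lem:res}(a) the $Y_n$ are disjoint, and $Y_n$ is empty unless $n\in N_t$.

Let $n\in N_t$. By Theorem \ref{thm:thick} the map in the statement is $\Spc\Phi_n$. By \ref{B:image} the image of $\Spc\Res_n$ is $\supp X^{[n]}$. By Lemma \ref{lem:res}(b) the preimage of $Y_n$ is the open subset $\Spc\cL$ of $\Spc\K_0$. So $\Spc\Phi_n$ has image $Y_n$.

Finally, Lemma \ref{lem:res}(c) shows that the support in $\Spc\cL$ of any $D\in\K_0$ is the preimage of $\supp\Ind_nD$. Such supports form a basis of closed sets, so $\Spc\Phi_n$ is an embedding.
\end{proof}

\section{The specialization order}
From now on $\operatorname{char}\kk=p$ and $t\in\F_p$.

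\subsection{Translations}\label{ssec:translation}
Let $u$ be the polynomial generator of $H^*(C_p;\kk)$. The unit of the tt-category $D^b(\kk C_p)[u^{-1}]$ has the Tate cohomology of $C_p$ as its homotopy ring. The norm and the augmentation of $\kk C_p$ define a class $\xi=\kappa(\eta,\varepsilon)\in\widehat H^{-1}(C_p;\kk)$. As in the introduction, for $g=Q^Ix\in\cG$ we write $Q^I\xi=c_gu^{-d_g}$, and we define $\theta_j$ and $T_j$ by \eqref{eq:theta} and \eqref{eq:T}. Note that $\theta_j$ extends to an automorphism of $R[u_1^{\pm1},\ldots,u_j^{\pm1}]$ fixing the $u_i$.

\begin{theorem}\label{thm:order}
We have $\cP(n,\fp)\sto\cP(m,\fq)$ if and only if $m=n+pj$ for some $j\geq0$ and $T_j(\fp)\subseteq\fq$.
\end{theorem}

The specializations come from finite groups acting on $m$ points with $n$ fixed points. Excision will show that there are no others. We first check that the stated relation is transitive.

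\begin{lemma}\label{lem:T}
For every homogeneous ideal $J$ we have $T_{i+j}(J)\subseteq T_j(T_i(J))$ and $T_p(J)\subseteq J$.
\end{lemma}

\begin{proof}
Write $u$ for the first $i$ variables and $v$ for the last $j$. Then $\theta_{i+j}$ is the composite of two commuting automorphisms $\theta^u,\theta^v$ of $R[u^{\pm1},v^{\pm1}]$. Let $f\in R[u,v]$ lie in the ideal generated by $\theta_{i+j}(J)$. The element $f'=(\theta^v)^{-1}f$ lies in $R[u,v^{\pm1}]$ and in the ideal generated by $\theta^u(J)$. Looking at each coefficient with respect to $v$, we get $f'(0,v)\in T_i(J)R[v^{\pm1}]$. So $f(0,v)\in R[v]$ lies in $\theta^v(T_i(J))R[v^{\pm1}]$, and $f(0,0)\in T_j(T_i(J))$.

For the second claim, set $u_1=\cdots=u_p$. This turns $\theta_p$ into the identity on $R$.
\end{proof}

\subsection{Finite groups}
Let a finite group $H$ act on a set $S$ with $|S|=m\in N_t$. The \'etale algebra $(\kk[S]\boxtimes\one)\oplus(\one\boxtimes X)$ has dimension $t$. It defines a tensor functor from $\uRep(S_t)$ to the tensor product of $\uRep(S_0)$ with the category of permutation modules of $H$. Passing to complexes and then to quotients gives a tt-functor
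\[
 \Psi_S:\K_t\longrightarrow\D_H.
\]
It is compatible with restriction to subgroups, and for trivial $H$ it is $\Phi_m$.

Suppose that $H$ is elementary abelian. For a character $\alpha:H\to C_p$ put $u_\alpha=\alpha^*u$. The reduced ring of $H^*(H;\kk)\otimes\pi_*E$ is the polynomial ring $R_H$ over $R$ on the classes $u_\alpha$ for a basis of characters. We identify $\Spc\D_H$ with $\Spech R_H$. Call a prime of $R_H$ \emph{faithful} if it contains no $u_\alpha$ with $\alpha\neq0$.

\begin{lemma}\label{lem:image}
Let $n=|S^H|$. For each orbit $O\subseteq S$ of size $p$, choose a character $\alpha_O$ whose kernel is its stabilizer. Define
\[
 \theta_S:R\to R_H[u_\alpha^{-1}\ |\ \alpha\neq0],\qquad g\longmapsto g+c_g\sum_{|O|=p}u_{\alpha_O}^{-d_g}.
\]
Then $\Spc\Psi_S$ sends a faithful prime $\fr$, viewed in this localization, to $\cP(n,\theta_S^{-1}\fr)$.
\end{lemma}

\begin{proof}
Let $\cT$ be the localization of $\D_H$ inverting all $u_\alpha$ with $\alpha\neq0$. For a non-trivial orbit $O$, some such $u_\alpha$ acts as zero on $\kk[O]$, so $\kk[O]$ vanishes in $\cT$. The functor $\K_t\to\cT$ is $\Res_n$ followed by the functor $\K_0\to\cT$ with
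\[
 X\longmapsto(\one\boxtimes X)\oplus\bigoplus_{|O|>1}\kk[O]\boxtimes\one.
\]
The latter kills $X$, so it factors through a tt-functor $\Theta:\cL\to\cT$. By the naturality of $\rho$, it is enough to show that $\Theta$ induces $\theta_S$ on reduced homotopy rings.

On each summand above the composite of unit and counit is zero. By Section \ref{ssec:kappa}, $\Theta(x)$ is therefore the sum of the classes $\kappa$ of the summands. The summand $\one\boxtimes X$ contributes $x$, and an orbit of size $p$ contributes $\alpha_O^*\xi$. A larger orbit $O$ maps onto an $H$-set $O'$ of size $p$, with fibres of size divisible by $p$. The induced map $\kk[O]\to\kk[O']$ preserves the counit and kills the unit, so $O$ contributes zero by \eqref{eq:kappa}. Hence
\[
 \Theta(x)=x+\sum_{|O|=p}\alpha_O^*\xi.
\]
Both $\Theta$ and the inflations $\alpha_O^*$ induce maps of $E_\infty$-algebras. Applying the additive operation $Q^I$ gives the formula for $g=Q^Ix$.
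\end{proof}

\begin{lemma}\label{lem:hypotheses}
Let $H=S_m$ act on $S=\{1,\ldots,m\}$. Then $\Psi_S$ induces a functor $F:\K_t/\ideal{X^{[m+1]}}\to\D_{S_m}$ satisfying conditions \textup{(i)} and \textup{(ii)} of Lemma \ref{lem:excision} for $a=X^{[m]}$.
\end{lemma}

\begin{proof}
We have $\Psi_SX^{[m+1]}=0$ and $Fa=\kk S_m\boxtimes\one$. Condition (ii) holds because $\cL$ is generated by its unit and the tensor product of $\kk S_m$ with any module is free.

It is enough to check (i) for $c=a\otimes C$ with $C\in\K_t$. Consider
\[
 \pi_*(a\otimes C)\longrightarrow\pi_*(Fa\otimes FC)\longrightarrow\pi_*\Phi_mC,
\]
where the second map forgets the action and projects to the summand of the tuple $(1,\ldots,m)$. This map is bijective by Frobenius reciprocity for $S_m$. By Lemma \ref{lem:res}(b) the adjunction between $\Res_m$ and $\Ind_m$ passes to the quotients, and the composite is its adjunction isomorphism. So the first map is bijective.
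\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Assume that $m=n+pj$ and $T_j(\fp)\subseteq\fq$. Let $H=C_p^j$ act on a set $S$ with $n$ fixed points and with one orbit of size $p$ for each factor. Then $R_H=R[u_1,\ldots,u_j]$ and $\theta_S=\theta_j$. The ideal
\[
 \fr=R_H\cap\theta_j(\fp)R[u_1^{\pm1},\ldots,u_j^{\pm1}]
\]
is a faithful prime with $\theta_S^{-1}\fr=\fp$. By assumption it is contained in $\fq+(u_1,\ldots,u_j)$. The first prime maps to $\cP(n,\fp)$ by Lemma \ref{lem:image}. The second comes from the trivial subgroup, so it maps to $\cP(m,\fq)$. Hence $\cP(n,\fp)\sto\cP(m,\fq)$.

Conversely, assume that $\cP(n,\fp)\sto\cP(m,\fq)$. Since $\supp X^{[n]}$ is closed, $m=n+pj$ with $j\geq0$. We use induction on $j$. The case $j=0$ is Theorem \ref{thm:points}, so let $j>0$.

By Lemmas \ref{lem:hypotheses} and \ref{lem:excision} there are $\cP'\sto\cQ'$ in $\Spc\D_{S_m}$, of which only $\cQ'$ lies in the support of $\kk S_m\boxtimes\one$, such that
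\[
 \cP(n,\fp)\sto\varphi(\cP'),\qquad\varphi(\cQ')\sto\cP(m,\fq).
\]
The modules $\kk[S_m/H]$, with $H$ elementary abelian, generate $D^b(\kk S_m)$ as a thick tensor ideal \cite{Car}. Restriction $\D_{S_m}\to\D_H$ is extension of scalars along the separable algebra $\kk[S_m/H]\boxtimes\one$, which has finite degree. By \ref{B:image} and \ref{B:up}, the pair $\cP'\sto\cQ'$ lifts to primes $\fr\subseteq\fr'$ of $R_H$ for some such $H$.

The prime $\fr'$ contains every $u_\alpha$, while $\fr$ does not. Both come from the intersection of the kernels of the characters $\alpha$ with $u_\alpha\in\fr$. Replacing $H$ by this subgroup, we may assume that $H\neq1$ and that $\fr$ is faithful. We have $\fr'=\fq'+(u_\alpha)_\alpha$, where $\varphi(\cQ')=\cP(m,\fq')$ and hence $\fq'\subseteq\fq$.

By Lemma \ref{lem:image} we have $\varphi(\cP')=\cP(n',\fp')$, where $n'=|S^H|<m$ and $\fp'=\theta_S^{-1}\fr$. By induction $n'=n+pi$ and $T_i(\fp)\subseteq\fp'$. Put $l=j-i$. Choose non-zero characters $\alpha_1,\ldots,\alpha_l$ as follows: take $\alpha_O$ for each orbit of size $p$, and take $|O|/p$ copies of one non-zero character for each larger orbit. Define $\lambda:R[u_1,\ldots,u_l]\to R_H$ by $u_r\mapsto u_{\alpha_r}$. The copies attached to a larger orbit cancel modulo $p$, so $\theta_S=\lambda\theta_l$.

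The prime $\lambda^{-1}\fr$ contains no $u_r$, and after inverting the $u_r$ it contains $\theta_l(\fp')$. It is contained in $\lambda^{-1}\fr'=\fq'+(u_1,\ldots,u_l)$. Hence $T_l(\fp')\subseteq\fq'$. Lemma \ref{lem:T} now gives
\[
 T_j(\fp)\subseteq T_l(T_i(\fp))\subseteq T_l(\fp')\subseteq\fq.\qedhere
\]
\end{proof}

\section{The classification and first examples}

\subsection{The lattice of thick tensor ideals}
For a thick tensor ideal $\mathcal I$ of $\K_t$ and $n\in N_t$, put
\[
 Z_n(\mathcal I)=\bigcup_{C\in\mathcal I}\Supp\pi_*\Phi_nC\subseteq\Spech R.
\]

\begin{theorem}\label{thm:classification}
The map $\mathcal I\mapsto(Z_n(\mathcal I))_{n\in N_t}$ is an isomorphism from the poset of non-zero thick tensor ideals of $\K_t$ to the poset of sequences of Thomason subsets of $\Spech R$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z_n=\Spech R$ for all large $n$;
\item $V(T_j(\fp))\subseteq Z_{n+pj}$ for all $\fp\in Z_n$ and $j\geq1$.
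\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{B:class} we have to describe the non-empty Thomason subsets $Z$ of $\Spc\K_t$. Such a subset contains the closed point $0$, so it is determined by the Thomason subsets $Z_n=Z\cap Y_n$ of $\Spech R$. These satisfy (i) by Proposition \ref{prop:closed} and (ii) by Theorem \ref{thm:order}.

Conversely, take a sequence as in the statement, and put $Z=\{0\}\cup\bigcup_nZ_n$. By (i), $Z$ is the union of some $\supp X^{[N]}$ and finitely many $Z_n$. Each $Y_n$ is constructible, so $Z$ is open in the constructible topology. By (ii) and Theorem \ref{thm:order} it is closed under specialization. Hence it is Thomason.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:many}
Let $n_0$ be the least element of $N_t$. Take any Thomason subset for $Z_{n_0}$, and take $Z_n=\Spech R$ for $n>n_0$. Both conditions of Theorem \ref{thm:classification} hold. The choices $Z_{n_0}=\bigcup_{g\in\Sigma}V(g)$ embed the power set of the infinite set $\cG$ into the lattice of thick tensor ideals. In particular this lattice is uncountable and satisfies neither chain condition. The stratum $Y_{n_0}$ already has infinite Krull dimension.
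\end{example}

\begin{corollary}\label{cor:exact}
Let $C\in\K_t$ and $n\in N_t$. If $C(n+p^2)$ is exact, then $C(n)$ is exact.
\end{corollary}

\begin{proof}
Let $\fm\subset R$ be the ideal of elements of positive degree. Evaluation at $\kk^n$ is $\Phi_n$ followed by the functor $\cL\to D^b(\kk)$ induced by $X\mapsto0$. On spectra this last functor has image $\fm$, so the kernel of evaluation is $\cP(n,\fm)$. By Lemma \ref{lem:T} we have $T_p(\fm)\subseteq\fm$. Theorem \ref{thm:order} gives $\cP(n+p^2,\fm)\subseteq\cP(n,\fm)$.
\end{proof}

\begin{example}
Let $p=2$ and $t=0$. Here $\xi=u^{-1}$, so $\theta_j(x)=x+u_1^{-1}+\cdots+u_j^{-1}$. Clearing denominators gives $xu_1+1$ for $j=1$, and $xu_1u_2+u_1+u_2$ for $j=2$. Thus $T_1((x))=R$ and $T_2((x))=0$. A complex with $Z_0=V(x)$ is therefore allowed to have $Z_2=\varnothing$, but it must have $Z_4=\Spech R$.

The complex $C=(\one\xrightarrow{\eta}X\xrightarrow{\varepsilon}\one)$ shows exactly this behaviour. Up to shift, $\Phi_0C=\cone(x)$, $\Phi_2C=0$ and $\Phi_4C=\one^{\oplus2}$. In particular $C(2)$ is exact while $C(0)$ is not, so $p^2$ cannot be replaced by $p$ in Corollary \ref{cor:exact}.
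\end{example}

\end{document}
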